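\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\GK}{GKdim}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fz}{\mathfrak z}
\newcommand{\fj}{\mathfrak j}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}
\newcommand{\cV}{\mathcal V}
\newcommand{\cM}{\mathcal M}
\newcommand{\cD}{\mathcal D}
\newcommand{\hW}{\widehat W}
\newcommand{\bu}{\mathbf u}
\newcommand{\bv}{\mathbf v}
\newcommand{\bw}{\mathbf w}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
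\newtheorem{example}[theorem]{Example}

\begin{document}
\title[Gelfand-Tsetlin modules and primitive ideals]{Gelfand-Tsetlin modules and the primitive ideals of Coulomb branch algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the primitive ideals of every quantized Coulomb branch in the sense of Braverman, Finkelberg and Nakajima. They correspond to pairs consisting of a torus in the gauge group and a finite-dimensional simple module over a smaller Coulomb branch algebra. Each of them is the annihilator of a simple Gelfand-Tsetlin module. For simply laced truncated shifted Yangians, and in particular for $\gl(n)$, we read off the annihilator of any simple Gelfand-Tsetlin module from its tableaux, and we determine the ring of fractions of every primitive quotient.
\end{abstract}

\maketitle

\section{Introduction}\label{sec-intro}

The theory of Gelfand-Tsetlin modules grew out of the wish to describe infinite-dimensional simple $\gl(n)$-modules by tableaux. Generic modules were constructed in \cite{DFO}, modules with singularities of index $2$ by Futorny, Grantcharov and Ramirez in \cite{FGR}, and modules with arbitrary singularities in \cite{RZ}. The simple Gelfand-Tsetlin modules were then parametrized in \cite{KTWWY} and \cite{Web}, and an algorithm for their characters was given in \cite{SW}. These papers also placed the subject in a wider setting. The central quotients of $U(\gl(n))$ are examples of the Coulomb branch algebras of \cite{BFN1}. So are the truncated shifted Yangians, the hypertoric enveloping algebras and the spherical cyclotomic Cherednik algebras.

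Let us describe this setting. Let $G$ be a connected complex reductive group with maximal torus $T$, Cartan subalgebra $\ft$ and Weyl group $W$. Let $N=\bigoplus_j N_j$ be a finite-dimensional representation of $G$, with a complex number $c_j$, its \emph{mass}, attached to each summand. The \emph{Coulomb branch algebra} $A=A(G,N)$ is an algebra of difference operators on $\ft$; its definition is recalled in \S\ref{sub-coulomb}. It contains the \emph{Gelfand-Tsetlin subalgebra} $\Gamma=\C[\ft]^W$. An $A$-module $M$ is a \emph{Gelfand-Tsetlin module} if $\Gamma$ acts locally finitely on it. We call the points of $\ft$ \emph{tableaux}, and write $\Supp M$ for the set of tableaux whose characters occur in $M$.

The first invariant of a simple module is its annihilator. This paper is about the following question.

\medskip
\noindent{\bf Problem:} {\it Classify the primitive ideals of $A$, and find the annihilators of the simple Gelfand-Tsetlin modules among them.}
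\medskip

For $\gl(n)$ the primitive ideals are known from the work of Duflo \cite{Du} and Joseph, see \cite{Jo}. Annihilators of Gelfand-Tsetlin modules are needed in the study of admissible affine vertex algebras, and were computed for strongly generic modules in \cite{AFR}. Gelfand-Kirillov dimensions were tabulated for $\gl(3)$ and $\gl(4)$ in \cite{SW}. For other Coulomb branch algebras the primitive ideals have been classified in special families: by Musson and Van den Bergh when $G$ is a torus \cite{MV}, and by Losev for finite W-algebras and symplectic reflection algebras \cite{Lo1}, \cite{Lo2}. Losev's method, developed further in \cite{Lo3}, starts from the symplectic leaves of a conical variety. A general Coulomb branch is not conical, and we make no use of its leaves.

Let $Z\subseteq T$ be a subtorus with Lie algebra $\fz$ and centralizer $L$ in $G$. Put
$$A_Z=A(L/Z,N^Z),$$
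with the masses inherited from $N$. This algebra is graded by a finite abelian group $\Pi_Z$ (see \S\ref{sub-local}), so its modules can be twisted by the characters of $\Pi_Z$. A \emph{cuspidal pair} is a pair $(Z,V)$, where $V$ is a finite-dimensional simple $A_Z$-module. Two cuspidal pairs are \emph{equivalent} if they differ by such a twist and by the action of $W$. We regard $\Supp V\subseteq\ft/\fz$ as a finite set of translates of $\fz$, and denote their union by $\Supp V+\fz$.

\medskip
\noindent{\bf Theorem A.} {\it Let $G$, $N$ and the masses be arbitrary.
\begin{itemize}
\item[(i)] There is a bijection $(Z,V)\mapsto P(Z,V)$ from the equivalence classes of cuspidal pairs to the prime ideals of $A$. Both sets are finite.
\item[(ii)] Every prime ideal of $A$ is the annihilator of a simple Gelfand-Tsetlin module. In particular, it is primitive.
\item[(iii)] Let $M$ be a simple Gelfand-Tsetlin module with annihilator $P(Z,V)$. Then the Zariski closure of $\Supp M$ is $W(\Supp V+\fz)$, and
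$$\GK M=\dim Z=\tfrac12\GK A/P(Z,V).$$
\end{itemize}}
\medskip

Part (ii) is a Duflo theorem for Coulomb branches. The finite-dimensional simple modules which enter part (i) are the modules with finite support in the parametrization of \cite{Web}. We do not reprove that parametrization, and our proofs do not depend on it.

For quivers the answer is simpler. Take a quiver without loops, with dimension vector $\bv$ and framing vector $\bw$. Let $A(\bv,\bw)$ be its Coulomb branch algebra, with arbitrary masses $c_{is}$ on the framing and mass zero on the arrows. For a tree, the last condition can always be achieved by a translation of $\ft$. A tableau now has one row $(x_{i1},\ldots,x_{iv_i})$ for each vertex $i$. We write $\cD_d$ for the skew field of fractions of the $d$-th Weyl algebra.

\medskip
\noindent{\bf Theorem B.} {\it
\begin{itemize}
\item[(i)] The primitive ideals of $A(\bv,\bw)$ are in bijection with the pairs $(\bu,V)$, where $0\le\bu\le\bv$ and $V$ is an isomorphism class of finite-dimensional simple $A(\bu,\bw)$-modules.
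\item[(ii)] Let $P(\bu,V)$ be the ideal attached to $(\bu,V)$, and let $d=\sum_i(v_i-u_i)$. For very general $x\in\C^d$, the space $\bigoplus_{y\in x+\Z^d}V\otimes T(y)$ carries the structure of a simple Gelfand-Tsetlin module with annihilator $P(\bu,V)$.
\item[(iii)] The Goldie ring of fractions of $A(\bv,\bw)/P(\bu,V)$ is $\Mat_{\dim V}(\cD_d)$.
\end{itemize}}
\medskip

For Dynkin quivers the algebras $A(\bv,\bw)$ are the truncated shifted Yangians \cite{BFN2}, \cite{Wee}. The quiver of type $A_{n-1}$ with $\bv=(1,\ldots,n-1)$ and $\bw=(0,\ldots,0,n)$ gives the central quotients of $U(\gl(n))$, see \cite[\S5]{Web}. Here the masses form the top row of a tableau $(v_{ki})$ of \cite{FGR}, and $x_{ki}=v_{ki}-\frac{n-k}{2}$. For $\gl(n)$, part (iii) is known: the skew field was found by Joseph \cite{Jo}, and the Goldie rank was identified with the dimension of a W-algebra module by Premet \cite{Pr}, see also \cite{Br}.

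Our third result computes annihilators. Fix a real number $R\ge0$ with $|\mathrm{Re}\,c_{is}|\le R$ for all masses. An entry of a tableau is \emph{outer} if its real part has absolute value greater than $R$. The \emph{core} of a tableau is obtained by deleting its outer entries. Among the cores of the tableaux in $\Supp M$, those with the fewest entries are the \emph{minimal cores} of $M$.

\medskip
\noindent{\bf Theorem C.} {\it Let $M$ be a simple Gelfand-Tsetlin module over $A(\bv,\bw)$, for a Dynkin quiver. The minimal cores of $M$ all have the same row lengths $\bu$, and they form the support of a unique finite-dimensional simple $A(\bu,\bw)$-module $V$. Moreover:
\begin{itemize}
\item[(i)] $\Ann M=P(\bu,V)$. Thus two simple Gelfand-Tsetlin modules have the same annihilator if and only if they have the same minimal cores.
\item[(ii)] $\GK M$ is the number of entries deleted to obtain a minimal core, and the Goldie rank of $\Ann M$ is $\dim V$.
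\end{itemize}}
\medskip

Theorem C puts no condition on the singularities of the tableaux or on the central character. Since highest weight modules are Gelfand-Tsetlin modules, it decides from the supports whether $\Ann M=\Ann L(\lambda)$. This is the question that arises in \cite{AFR}.

We do not describe the inclusions between primitive ideals. We also leave open the multiplicative case.

\medskip
\noindent{\bf Conjecture 1.} Parts (i) and (ii) of Theorem A hold for quantized $K$-theoretic Coulomb branches when $q$ is not a root of unity.
\medskip

The proofs rest on a pair of maps between the ideals of $A$ and those of $A_Z$. The idea of such a pair, and the notation for it, are Losev's \cite{Lo1}. We construct the maps by inverting elements of the Gelfand-Tsetlin subalgebra. This localization is of the kind used in \cite{BE}, \cite[\S5]{BFN1} and \cite{KWWY} to pass to a Levi subgroup. The idea of studying ideals and growth through Zariski closures of supports comes from \cite{MV}; compare also \cite{KWWY}, \cite{SW}.

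Section \ref{sec-prelim} recalls Coulomb branch algebras and their Gelfand-Tsetlin modules. Section \ref{sec-zero} studies the zero set of an ideal in $\ft$. The two maps between ideals are constructed in Section \ref{sec-dagger}. In Section \ref{sec-modules} we build a family of Gelfand-Tsetlin modules from each cuspidal pair, and Section \ref{sec-quiver} deals with quivers. Theorems A, B and C are proved in Section \ref{sec-proofs}.

\section{Index of notations}
Each symbol is listed under the place where it is defined.\\
\S\ref{sec-intro}. $G$, $N$, $\ft$, $W$, $\Gamma$, $Z$, $\fz$, $L$, $A_Z$, $A(\bv,\bw)$, $\cD_d$, $R$.\\
\S\ref{sub-conv}. $X$, $\Lambda$, $K$, $\hW$, $t_\nu$, $s_\beta$, $\supp a$, $\fp_w$.\\
\S\ref{sub-coulomb}. $\Xi$, $\bar\varphi$, $b_\nu$, $F_m$, $F$, $A$, $\widetilde M$.\\
\S\ref{sub-gt}. $\widetilde M_x$, $\Supp M$, $r_\nu$, $p_\nu$.\\
\S\ref{sec-zero}. $\cV(I)$.\\
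\S\ref{sub-local}. $W_Z$, $W(Z)$, $\ft'$, $X'$, $X''$, $\Pi_Z$, $E$, $F'$, $S$, $E_S$, $I_S$, $E(\fj)$.\\
\S\ref{sub-maps}. $I_\dagger$, $C_\fj$, $\cM_\fj$, $\fj^\dagger$, $\fm(V)$, $P(Z,V)$.\\
\S\ref{sec-modules}. $T(y)$, $M(x)$.

\section{Preliminaries}\label{sec-prelim}

\subsection{Conventions}\label{sub-conv}
We work over $\C$. Ideals are two-sided unless we say otherwise. A property holds for \emph{very general} points if it holds outside a countable union of proper closed subvarieties.

Let $X\subseteq\ft$ be the cocharacter lattice of $T$. We fix a $W$-invariant positive definite rational form on $X$. Put $\Lambda=\C[\ft]$ and $K=\C(\ft)$. The group $\hW=W\ltimes X$ acts on $\ft$, and $t_\nu$ denotes translation by $\nu\in X$. An \emph{affine root} is a function $\beta=\alpha+j$, with $\alpha$ a root and $j\in\Z$. The reflection in $\beta=0$ is denoted by $s_\beta$; its translation part lies in the coroot lattice.

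We write the elements of the skew group algebra $K*\hW$ with coefficients on the right:
$$a=\sum_w w\,a_w,\qquad fw=w\,(f\circ w),\qquad \supp a=\{w\mid a_w\ne0\}.$$
The ring $\Lambda\otimes\Lambda$ acts by $(f\otimes g)\cdot a=fag$. This multiplies $a_w$ by $(f\circ w)g$. Let $\fp_w\subseteq\Lambda\otimes\Lambda$ be the ideal of the graph $\{(wx,x)\mid x\in\ft\}$. Acting by an element of $\fp_w$ deletes the $w$-term of $a$, and acting by an element of $1+\fp_w$ leaves that term unchanged.

\subsection{Coulomb branch algebras}\label{sub-coulomb}
Let $\Xi$ be the multiset of affine functions $\varphi=\xi+c_j$, where $\xi$ runs over the weights of $N_j$. We write $\bar\varphi=\xi$ for the linear part of $\varphi$. Let $m$ be an indeterminate, and for $\nu\in X$ put
$$b_\nu=\prod_{\varphi\in\Xi}\ \prod_{1\le j\le\bar\varphi(\nu)}\bigl(\varphi+m+j-\tfrac12\bigr)\in\Lambda[m].$$

\begin{definition}
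Let $F_m$ be the set of finite sums $\sum_w w\,a_w$, with $a_w\in K[m]$, which satisfy the following conditions.
\begin{itemize}
\item[(R1)] Each $a_w$ has at most simple poles, and only along affine root hyperplanes. The difference $a_w-a_{ws_\beta}$ has no pole along $\beta=0$.
\item[(R2)] If $w=\sigma t_\nu$ with $\sigma\in W$, then $b_\nu$ divides the numerator of $a_w$.
\end{itemize}
Let $F=F(G,N)\subseteq K*\hW$ be the image of $F_m$ under $m\mapsto0$. We put $A(G,N)=eFe$, where $e=|W|^{-1}\sum_{\sigma\in W}\sigma$.
\end{definition}

This is the usual algebra, written in the residue form of \cite{GKV}; see also \cite{Kl}. Indeed, (R1) alone defines $\mathcal H[m]$, where $\mathcal H$ is the extended affine nil Hecke algebra \cite{KK}, \cite{Gi}. Let $\Phi$ be the product of the values of Euler's gamma function at $\varphi+m+\frac12$, for $\varphi\in\Xi$. The coefficients of $\Phi^{-1}a\Phi$ are $a_w\Phi/(\Phi\circ w)$. The ratio $\Phi/(\Phi\circ w)$ is a rational function whose denominator in lowest terms is $b_\nu$. It has no zero or pole along $\beta=0$, and on this hyperplane it is the same for $w$ and for $ws_\beta$. Therefore
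$$F_m=\mathcal H[m]\cap\Phi\,\mathcal H[m]\,\Phi^{-1}.$$
In particular $F$ is an algebra. By Teleman's theorem \cite{Te}, the spherical part of this intersection is the quantized Coulomb branch of \cite{BFN1} with one additional mass $m$ scaling $N$. So $A(G,N)$ is the algebra of \cite{BFN1} at $\hbar=1$ with the masses $c_j$.

We use two further facts from the literature.
\begin{itemize}
\item[(C1)] The algebra $A$ is finitely generated and Noetherian.
\item[(C2)] For a Dynkin quiver, $A(\bv,\bw)$ is a quotient of a shifted Yangian, and $\Gamma$ is the image of its Cartan subalgebra \cite{BFN2}, \cite{Wee}. Hence $A=A^-\Gamma A^+$, where the subalgebra $A^\pm$ is generated by elements that change the sum of the entries of a tableau by $\pm1$.
\end{itemize}
For (C1), see \cite[\S6]{BFN1}. There the quantized algebra is filtered by dominant coweights, and the proof of Proposition 6.8 shows that the associated graded algebra is finitely generated and commutative modulo $\hbar$ and the masses. This associated graded algebra is nonnegatively graded if the monopole operator of coweight $\lambda$, dressed by $f$, is given degree $\deg f+\frac12\sum_\varphi|\bar\varphi(\lambda)|$. So both properties lift to it, and from it to $A$.

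The algebra $F$ contains the finite nil Hecke algebra $\End_\Gamma(\Lambda)\cong\Mat_{|W|}(\Gamma)$, and in particular $\Lambda$ and $W$. The idempotent $e$ has rank one in this matrix algebra, so
$$F\cong\Mat_{|W|}(A).$$
We identify the ideals of $A$ with those of $F$. An $A$-module $M$ corresponds to the $F$-module $\widetilde M=Fe\otimes_AM=\Lambda\otimes_\Gamma M$. Gelfand-Kirillov dimensions are not affected.

\subsection{Gelfand-Tsetlin modules}\label{sub-gt}
For $x\in\ft$ let $\widetilde M_x$ be the generalized eigenspace of $\Lambda$ at $x$. Then $M$ is a Gelfand-Tsetlin module exactly when $\widetilde M=\bigoplus_x\widetilde M_x$, and $\Supp M=\{x\mid\widetilde M_x\neq0\}$. Since $\prod_{w\in\supp a}\fp_w$ kills $a$, we have
$$a\widetilde M_x\subseteq\sum_{w\in\supp a}\widetilde M_{wx}.$$
So the support of a simple Gelfand-Tsetlin module lies in one $\hW$-orbit. The next lemma is a form of the Futorny-Ovsienko bound \cite{FO}, \cite{Web}.

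\begin{lemma}\label{lem-bound}
If $M$ is a simple Gelfand-Tsetlin module, then $\dim\widetilde M_x\le|W|$ for all $x$.
\end{lemma}
\begin{proof}
The stabilizer $\hW_x$ has order $r\le|W|$. The algebra $F_x=F\cap(K*\hW_x)$ preserves $\widetilde M_x$. Take nonzero $v,v'\in\widetilde M_x$, and $a\in F$ with $av=v'$. Let $\mathfrak n$ be the maximal ideal of $(x,x)$ in $\Lambda\otimes\Lambda$. For $k\gg0$, the $x$-component of $(g\cdot a)v$ vanishes for all $g\in\mathfrak n^k$. Choose $g\in1+\mathfrak n^k$ lying in $\fp_w$ for all $w\in\supp a\setminus\hW_x$. Then $g\cdot a\in F_x$ and $(g\cdot a)v=v'$.

Thus $\widetilde M_x$ is zero or simple over $F_x$. The algebra $F_x$ has countable dimension and embeds in $K*\hW_x\cong\Mat_r(K^{\hW_x})$. By Kaplansky's theorem, its simple modules have dimension at most $r$.
\end{proof}

Two tableaux $x,y$ lie in the same \emph{chamber} if $y-x\in X$, and $\varphi(x)$ and $\varphi(y)$ have the same sign for every $\varphi\in\Xi$ with $\varphi(x)\in\frac12+\Z$. Every coset of $X$ is a finite union of chambers. For $\nu\in X$ put
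$$r_\nu=t_\nu\,b_\nu|_{m=0}\in F,\qquad p_\nu=r_{-\nu}r_\nu\in\Lambda.$$
We have $p_\nu(x)=b_{-\nu}(x+\nu)\,b_\nu(x)$ at $m=0$. Hence
\begin{equation}\label{eq-p}
p_\nu(x)\ne0\iff x\text{ and }x+\nu\text{ lie in the same chamber.}
\end{equation}
In that case $r_\nu$ maps $\widetilde M_x$ injectively to $\widetilde M_{x+\nu}$. So $\Supp M$ is a union of chambers, as in \cite{MV}, \cite{Web}.

\section{Zero sets of ideals}\label{sec-zero}

For an ideal $I$ of $F$, let $\cV(I)\subseteq\ft$ be the zero set of $I\cap\Lambda$. It is $W$-stable. If $M$ is a simple Gelfand-Tsetlin module, then
\begin{equation}\label{eq-closure}
\cV(\Ann M)=\overline{\Supp M}.
\end{equation}
Indeed, if $f\in\Lambda$ vanishes on $\Supp M$, then $f^{|W|}$ kills $\widetilde M$ by Lemma \ref{lem-bound}. The other inclusion is clear.

A \emph{flat} is a nonempty subset of $\ft$ defined by equations $\varphi=j+\frac12$, with $\varphi\in\Xi$ and $j\in\Z$. The space $\ft$ itself is a flat. There are countably many flats.

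\begin{lemma}\label{lem-flat}
For every ideal $I$, the set $\cV(I)$ is a union of chambers, and its irreducible components are flats.
\end{lemma}
\begin{proof}
If $f\in I\cap\Lambda$, then $r_{-\nu}fr_\nu=p_\nu\,(f\circ t_\nu)\in I\cap\Lambda$. With \eqref{eq-p}, this gives the first claim.

Let $Y$ be a component. Let $\Xi_Y$ consist of those $\varphi$ whose restriction to $Y$ is a constant in $\frac12+\Z$, and let $\fz$ be the common kernel of their linear parts. Then $Y$ lies in a flat $y+\fz$. For $\nu\in X\cap\fz$, the factors of $p_\nu$ involve only functions $\varphi\notin\Xi_Y$. So $p_\nu$ is not identically zero on $Y$, and $Y+\nu\subseteq\cV(I)$. As $X\cap\fz$ is Zariski dense in $\fz$, we get $y+\fz\subseteq\cV(I)$. Thus $Y=y+\fz$.
\end{proof}

\begin{lemma}\label{lem-finite}
\begin{itemize}
\item[(i)] An ideal $I$ has finite codimension if and only if $\cV(I)$ is finite. In particular, a product of ideals of finite codimension has finite codimension.
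\item[(ii)] $A$ has finitely many finite-dimensional simple modules.
\end{itemize}
\end{lemma}
\begin{proof}
(i) Only one implication needs proof. Suppose that $\cV=\cV(I)$ is finite, so that $I_0=I\cap\Lambda$ has finite codimension in $\Lambda$. The set $\Sigma=\{w\mid w\cV\cap\cV\ne\emptyset\}$ is finite. For $w\notin\Sigma$, the ideal $\fp_w$ is comaximal with $I_0\otimes\Lambda+\Lambda\otimes I_0$. Hence each element of $F$ is congruent modulo $I$ to one supported on $\Sigma$.

By (R1), an element supported on $\Sigma$ has poles only along those $\beta=0$ with $s_\beta\in\Sigma^{-1}\Sigma$, and they are simple. So these elements form a finitely generated right $\Lambda$-module. Its image $F/I$ is killed by $I_0$, and is therefore finite-dimensional.

(ii) Let $V$ be such a module. By \eqref{eq-closure} and Lemma \ref{lem-flat}, each point of $\Supp V$ is a flat. The zero-dimensional flats lie in finitely many cosets of $X$, and $\Supp V$ is a union of finite chambers in these cosets. So one finite set contains the supports of all such $V$. By Lemma \ref{lem-bound}, all of them are killed by one ideal $I$ with $\cV(I)$ finite. Now apply (i).
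\end{proof}

\section{Restriction and induction of ideals}\label{sec-dagger}

In this section we fix a subtorus $Z\subseteq T$.

\subsection{The local form of $F$}\label{sub-local}
Let $W_Z$ be the pointwise stabilizer of $\fz$ in $W$, which is the Weyl group of $L$. Let $W(Z)$ be the normalizer of $\fz$ in $W$, and put $\hW_Z=W_Z\ltimes X$.

Write $\ft=\ft'\oplus\fz$ with $\ft'=\fz^\perp$. Let $X'$ and $X''$ be the projections of $X$ to $\ft'$ and $\fz$. Then $\ft'$ is the Cartan subalgebra of $L/Z$, and $X'$ is its cocharacter lattice. Define the finite group
$$\Pi_Z=X/\bigl((X\cap\ft')\oplus(X\cap\fz)\bigr)\cong X'/(X\cap\ft')\cong X''/(X\cap\fz).$$
The class of $\nu\in X''$ in $\Pi_Z$ is denoted by $[\nu]$. Put
$$E=F(L,N^Z)\subseteq K*\hW_Z,\qquad F'=F(L/Z,N^Z)\cong\Mat_{|W_Z|}(A_Z).$$
Conditions (R1) and (R2) relate $w$ only to the elements $ws_\beta$, and the coroots of $L$ lie in $X\cap\ft'$. So the translation part gives a grading of $F'$, and of $A_Z$, by $\Pi_Z$. From now on ``graded'' refers to this grading. The group $W(Z)$ acts on $E$ and $F'$ by conjugation, and it permutes the graded ideals of $F'$.

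The conditions defining $E$ involve only functions on $\ft'$. Expanding the coefficients in monomials on $\fz$, we obtain
$$E=\bigoplus_{\nu\in X''}F'_{[\nu]}\otimes t_\nu\C[\fz]\ \subseteq\ F'\otimes(\C[\fz]*X'').$$
For a graded ideal $\fj$ of $F'$ put $E(\fj)=\bigoplus_\nu\fj_{[\nu]}\otimes t_\nu\C[\fz]$.

\begin{lemma}\label{lem-idealsE}
The map $\fj\mapsto E(\fj)$ is a bijection from the graded ideals of $F'$ to the ideals of $E$.
\end{lemma}
\begin{proof}
Let $J$ be an ideal of $E$. It is stable under commutators with linear functions on $\fz$, so $J=\bigoplus_\nu t_\nu J_\nu$ with $J_\nu\subseteq F'_{[\nu]}\otimes\C[\fz]$. For $\mu\in X\cap\fz$, the element $t_\mu$ is a unit of $E$. So $J_\nu$ depends only on $[\nu]$ and is stable under translation by $X\cap\fz$. It is then stable under differentiation along $\fz$. It is also stable under multiplication by $\C[\fz]$. Hence $J_\nu=\fj_{[\nu]}\otimes\C[\fz]$ for a subspace $\fj_{[\nu]}\subseteq F'_{[\nu]}$. These subspaces form an ideal because $X''\to\Pi_Z$ is onto. Injectivity is clear.
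\end{proof}

Let $S\subseteq\Lambda$ be the set of polynomials that vanish identically on no translate of $\fz$. It is multiplicative, and it is stable under $W(Z)$ and under translations. It contains $\C[\fz]\setminus\{0\}$ and all affine functions that are nonconstant along $\fz$.

If $J$ is a $\Lambda$-subbimodule of $K*\hW_Z$, then
\begin{equation}\label{eq-ore}
JS^{-1}=S^{-1}J.
\end{equation}
To see this, let $a\in J$ and $s\in S$. The product $\prod_{w\in\supp a}\bigl((s\circ w^{-1})\otimes1-1\otimes s\bigr)$ kills $a$. Expanding it, we find $s'a\in Js$ with $s'=\prod_w s\circ w^{-1}\in S$. This gives one inclusion, and the other is symmetric. In particular, $E_S=ES^{-1}$ is an algebra.

For $a\in F$ write $a=\sum_\sigma\sigma a^\sigma$, where $\sigma$ runs over representatives of $W/W_Z$ and $a^\sigma\in K*\hW_Z$. The trivial coset is represented by $1$.

\begin{proposition}\label{prop-local}
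\begin{itemize}
\item[(i)] We have $FS^{-1}=\bigoplus_\sigma\sigma E_S$.
\item[(ii)] If $I$ is an ideal of $F$, then $I_S=IS^{-1}\cap E_S$ is an ideal of $E_S$, and $IS^{-1}=\bigoplus_\sigma\sigma I_S$.
\end{itemize}
\end{proposition}
\begin{proof}
(i) Let $a\in F_m$. Let $s$ be the product of the affine roots that are nonconstant along $\fz$ and occur in the denominators of $a$. The other affine roots are those of $L$, and their reflections lie in $\hW_Z$. So each $a^\sigma s$ satisfies (R1) for $L$. It satisfies (R2) for $N^Z$, which is weaker than (R2) for $N$.

Conversely, let $a$ satisfy (R1) and (R2) for $(L,N^Z)$. Then it satisfies (R1) for $G$. The factors of $b_\nu$ that may be missing from its numerators have the form $\varphi+m+j-\frac12$ with $\bar\varphi|_\fz\ne0$. So $as\in F_m$ for a product $s$ of such factors. Setting $m=0$ proves both inclusions.

(ii) Suppose that $w$ and $w'$ lie in different left cosets of $\hW_Z$. Their linear parts differ on $\fz$, so $\ell\circ w-\ell\circ w'\in S$ for some linear function $\ell$. The ideal $\fp_w+\fp_{w'}$ contains $1\otimes(\ell\circ w-\ell\circ w')$. Hence $\fp_w$ and $\fp_{w'}$ become comaximal in $\Lambda\otimes\Lambda S^{-1}$. By the Chinese remainder theorem, $\sigma a^\sigma\in\Lambda a\Lambda S^{-1}$ for all $a$ and $\sigma$. Since $W\subseteq F$, this gives the decomposition of $IS^{-1}$.

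Finally, $I_S=(I\cap(K*\hW_Z))S^{-1}$ and $E_S=(F\cap(K*\hW_Z))S^{-1}$. So $I_S$ is an ideal by \eqref{eq-ore}.
\end{proof}

\subsection{The two maps}\label{sub-maps}
For an ideal $I$ of $F$, define the graded ideal $I_\dagger$ of $F'$ by
$$E(I_\dagger)=I_S\cap E.$$
Then $I_S=E(I_\dagger)S^{-1}$. The ideal $I_\dagger$ is $W(Z)$-stable, and it is proper if and only if $I\cap S=\emptyset$.

In the other direction, let $\fj$ be a graded ideal of finite codimension in $F'$. Its zero set $\cV(\fj)\subseteq\ft'$ is finite. Consider the algebra
$$C_\fj=\bigoplus_{\nu\in X''}(F'/\fj)_{[\nu]}\otimes t_\nu\C(\fz).$$
An element $s\in S$ maps to the commutative Artinian subring $(\C[\ft']/\fj\cap\C[\ft'])\otimes\C(\fz)$. Its residues there are the nonzero functions $s|_{y+\fz}$, for $y\in\cV(\fj)$. So it is invertible. Hence $E\to C_\fj$ extends to a surjection $E_S\to C_\fj$, whose kernel is $E(\fj)S^{-1}$. By Proposition \ref{prop-local} we may form the $(F,C_\fj)$-bimodule
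$$\cM_\fj=FS^{-1}\otimes_{E_S}C_\fj=\bigoplus_{\sigma\in W/W_Z}\sigma C_\fj,$$
and we put $\fj^\dagger=\Ann_F\cM_\fj$.

\begin{proposition}\label{prop-dagger}
Let $\fj$ be a graded ideal of finite codimension in $F'$.
\begin{itemize}
\item[(i)] For ideals $I_1,\ldots,I_k$ of $F$, we have $I_1\cdots I_k\subseteq\fj^\dagger$ if and only if $(I_1)_\dagger\cdots(I_k)_\dagger\subseteq\fj$.
\item[(ii)] $\cV(\fj^\dagger)=W(\cV(\fj)+\fz)$.
\item[(iii)] $(\fj^\dagger)_\dagger=\bigcap_{\tau\in W(Z)}\tau(\fj)$.
\end{itemize}
\end{proposition}
\begin{proof}
(i) By Proposition \ref{prop-local}(ii), $I\cM_\fj=\cM_\fj\bar I_S$, where $\bar I_S$ is the image of $I_S$ in $C_\fj$. This image is $\bigoplus_\nu(\bar I_\dagger)_{[\nu]}\otimes t_\nu\C(\fz)$, where $\bar I_\dagger$ is the image of $I_\dagger$ in $F'/\fj$. Apply this $k$ times, and use that $\cM_\fj$ is free over $C_\fj$.

(ii) A polynomial $f$ preserves each summand $\sigma C_\fj$. It kills this summand if and only if $f\circ\sigma\in(\fj\cap\C[\ft'])\otimes\C[\fz]$.

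(iii) The left side lies in $\fj$ by (i), and it is $W(Z)$-stable. So it lies in $\fj_0=\bigcap_\tau\tau(\fj)$.

Conversely, let $b\in E(\fj_0)$, and choose $s\in S$ with $bs\in F$. For $\sigma\notin W(Z)$ and $y\in\cV(\fj)$, the affine subspace $\sigma(y+\fz)$ is not parallel to $\fz$. So an affine function in $S$ vanishes on it. A power $s'$ of the product of these functions kills $\sigma C_\fj$ for all $\sigma\notin W(Z)$. For $\sigma\in W(Z)$, the element $bss'$ kills $\sigma C_\fj$, because $\sigma^{-1}bss'\sigma\in E(\fj)$. Thus $bss'\in\fj^\dagger$, and $b\in(\fj^\dagger)_S$.
\end{proof}

\begin{proposition}\label{prop-prime}
Let $P$ be a prime ideal of $F$. Suppose that some component of maximal dimension of $\cV(P)$ is a translate of $\fz$. Then $P_\dagger$ is a proper ideal of finite codimension, and $P=(P_\dagger)^\dagger$.
\end{proposition}
\begin{proof}
All elements of $P\cap\Lambda$ vanish on a translate of $\fz$. So $P\cap S=\emptyset$, and $P_\dagger$ is proper.

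Let $y_1+\fz,\ldots,y_k+\fz$, with $y_i\in\ft'$, be the components of $\cV(P)$ which are translates of $\fz$. By Lemma \ref{lem-flat}, every other component is an affine subspace of dimension at most $\dim\fz$. It is not stable under $\fz$, so an affine function in $S$ vanishes on it. Let $s$ be the product of these functions. If $f\in\C[\ft']$ vanishes at all $y_i$, then a power of $fs$ lies in $P$, and so a power of $f$ lies in $P_\dagger$. Hence $\cV(P_\dagger)$ is finite. By Lemma \ref{lem-finite}(i) applied to $F'$, the ideal $P_\dagger$ has finite codimension.

Put $J=(P_\dagger)^\dagger$. By Proposition \ref{prop-dagger}(i), $P\subseteq J$ and $J_\dagger\subseteq P_\dagger$. Therefore $JS^{-1}=PS^{-1}$. By (C1), $J$ is finitely generated as a left ideal, so $Js'\subseteq P$ for a single $s'\in S$. Then $JFs'\subseteq P$. Since $P$ is prime and $s'\notin P$, we conclude that $J=P$.
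\end{proof}

\begin{definition}
For a cuspidal pair $(Z,V)$, let $\fm(V)$ be the largest graded ideal of $F'$ which kills $\widetilde V$. We put $P(Z,V)=\fm(V)^\dagger$.
\end{definition}

The ideal $\fm(V)$ is the intersection of the annihilators of the twists of $\widetilde V$ by the characters of $\Pi_Z$. So Proposition \ref{prop-dagger} gives
\begin{equation}\label{eq-PZV}
\cV(P(Z,V))=W(\Supp V+\fz),\qquad P(Z,V)_\dagger=\bigcap_{V_1}\Ann\widetilde V_1,
\end{equation}
where $V_1$ runs over the twists of the $W(Z)$-conjugates of $V$. In particular, $P(Z,V)_\dagger$ is maximal among the proper graded $W(Z)$-stable ideals of $F'$.

\begin{proposition}\label{prop-gk}
We have $\GK F/P(Z,V)=2\dim Z$.
\end{proposition}
\begin{proof}
Put $d=\dim Z$ and $\fm=\fm(V)$. We compute in the faithful module $\cM_\fm$.

Let $\nu_1,\ldots,\nu_d$ be a basis of $X\cap\fz$. For $\nu\in X\cap\fz$ we have $r_\nu\in t_\nu S$. So the elements $r_{\nu_1}^{k_1}\cdots r_{\nu_d}^{k_d}f$, with $f$ a monomial on $\fz$, have linearly independent images in $C_\fm$. This gives the lower bound.

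For the upper bound, choose a finite generating set of $F$ containing $W$, and lift it to $F_m$. Let $a$ be a product of at most $k$ generators. Then $a$ is supported on elements $\sigma t_\nu$ with $|\nu|=O(k)$, and its coefficients are rational functions of degree $O(k)$. By (R1), its poles lie on a set of $O(k)$ affine root hyperplanes which depends only on $k$. Let $s_k\in S$ be the product of those affine roots from this set that are nonconstant along $\fz$. The proof of Proposition \ref{prop-local}(i) shows that $a^\sigma s_k\in E$. The numerators of $a^\sigma s_k$ have degree $O(k)$, so
$$a^\sigma s_k\in\bigoplus_{|\nu|=O(k)}F'_{[\nu]}\otimes t_\nu\C[\fz]_{\le O(k)}.$$
The image of this space in $C_\fm$ has dimension $O(k^{2d})$. The action of $a$ on $\cM_\fm$ is determined by the images of the elements $(a\tau)^\sigma$ with $\tau\in W$. The bound follows.
\end{proof}

\section{New simple Gelfand-Tsetlin modules}\label{sec-modules}

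Fix a cuspidal pair $(Z,V)$, and put $P=P(Z,V)$. The action of $F$ on $\cM_{\fm(V)}$, followed by the action of $F'$ on $\widetilde V$, gives a homomorphism
$$\psi:F/P\longrightarrow\Mat_{|W/W_Z|}\bigl(\End\widetilde V\otimes(\C(\fz)*X'')\bigr).$$
One may view $\psi$ as a set of Gelfand-Tsetlin formulas with matrix coefficients.

Since $F$ has countable dimension, the rational functions occurring in $\psi$ are regular on $x+X''$ for very general $x\in\fz$. Introduce symbols $T(y)$ for $y\in x+X''$, with $fT(y)=f(y)T(y)$ and $t_\nu T(y)=T(y+\nu)$. Then $\psi$ defines an $F/P$-module
$$\widetilde M(x)=\bigoplus_{\sigma\in W/W_Z}\sigma M_0,\qquad M_0=\bigoplus_{y\in x+X''}\widetilde V\otimes T(y).$$
A polynomial $f$ acts on $\sigma M_0$ as $f\circ\sigma$ acts on $M_0$. So
$$M(x)=e\widetilde M(x)\cong\bigoplus_{y\in x+X''}V\otimes T(y)$$
is a Gelfand-Tsetlin $A$-module with support $W(\Supp V+x+X'')$, where $\Supp V$ is viewed in $\ft'$.

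\begin{theorem}\label{thm-modules}
Let $x\in\fz$ be very general.
\begin{itemize}
\item[(i)] Every simple subquotient of $M(x)$ has annihilator $P$.
\item[(ii)] If $\Pi_Z$ is trivial, then $M(x)$ is simple.
\end{itemize}
\end{theorem}
\begin{proof}
(i) There are countably many flats. So we may assume that any flat which contains a point $y+x+\nu$, with $y\in\Supp V$ and $\nu\in X''$, contains all of $y+\fz$.

Let $I\supseteq P$ be the annihilator of a simple subquotient. The set $\cV(I)$ is $W$-stable and meets $\Supp M(x)$, so it contains such a point. By Lemma \ref{lem-flat}, it contains a translate of $\fz$. Hence $I\cap S=\emptyset$ and $I_\dagger$ is proper. By the maximality noted after \eqref{eq-PZV}, $I_\dagger=P_\dagger\subseteq\fm(V)$. So $I\subseteq P$ by Proposition \ref{prop-dagger}(i).

(ii) In this case $E=F'\otimes(\C[\fz]*X'')$, and $M_0$ is a simple $E$-module. For each $b$ in a basis of $E$, choose $s_b\in S$ with $bs_b\in F$. For very general $x$, all $s_b$ act invertibly on $M_0$, and the summands $\sigma M_0$ have disjoint supports.

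A nonzero submodule of $\widetilde M(x)$ is $W$-stable and is the sum of its generalized eigenspaces. So it has a nonzero intersection $U$ with $M_0$. This intersection is stable under each $bs_b$. It is also stable under $s_b^{-1}$, because $\Lambda$ acts locally finitely. Hence $U$ is an $E$-submodule, $U=M_0$, and the submodule is all of $\widetilde M(x)$.
\end{proof}

\section{Quivers}\label{sec-quiver}

Let $A=A(\bv,\bw)$ for a quiver without loops. Then $G=\prod_iGL(v_i)$, and we use the standard form on $X$. The multiset $\Xi$ consists of the functions $x_{ir}-x_{js}$, for each arrow $j\to i$, and the functions $x_{ir}-c_{is}$ with $1\le s\le w_i$. For a set $O$ of positions in a tableau, let $\C^O\subseteq\ft$ be the corresponding coordinate subspace. Let $O(x)$ be the set of positions of the outer entries of $x$.

\begin{lemma}\label{lem-outer}
The Zariski closure of the chamber of a tableau $x$ contains $x+\C^{O(x)}$.
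\end{lemma}
\begin{proof}
Put $O=O(x)$, and let $\eta\in\mathbb R^O$ consist of the real parts of the outer entries. Suppose that $\varphi(x)\in\frac12+\Z$ and that $\varphi$ involves a position in $O$. If it involves two such positions, then $\bar\varphi(\eta)=\varphi(x)$. Otherwise $\varphi(x)=\pm(x_{ir}-y)$ with $|\mathrm{Re}\,y|\le R<|\mathrm{Re}\,x_{ir}|$. In both cases $\bar\varphi(\eta)$ is nonzero and has the sign of $\varphi(x)$.

Therefore $x+\nu$ lies in the chamber of $x$ for all $\nu\in\Z^O$ in an open cone around $\eta$. These $\nu$ are Zariski dense in $\C^O$.
\end{proof}

Suppose now that $\fz=\C^O$, where $O$ has $v_i-u_i$ positions in row $i$, and put $d=|O|$. Since there are no loops, a function $\varphi\in\Xi$ is constant along $\fz$ exactly when it involves no position in $O$. Hence
\begin{equation}\label{eq-quiver}
A_Z=A(\bu,\bw),\qquad\Pi_Z=0,\qquad W(Z)=W_Z\times H,
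\end{equation}
where $H=\prod_iS_{v_i-u_i}$ acts trivially on $F'$.

\begin{proposition}\label{prop-frac}
If $V$ is a finite-dimensional simple $A(\bu,\bw)$-module, then $\Frac(A/P(Z,V))\cong\Mat_{\dim V}(\cD_d)$.
\end{proposition}
\begin{proof}
Put $P=P(Z,V)$ and $C=C_{\fm(V)}=\End\widetilde V\otimes(\C(\fz)*\Z^d)$. We regard $B=F/P$ as an algebra of operators on $\cM=\cM_{\fm(V)}$.

Let $\cM_1=\bigoplus_{h\in H}hC$. Then $\cM=\bigoplus_\sigma\sigma\cM_1$, where $\sigma$ runs over representatives of $W/W(Z)$. Let $\varepsilon$ be the projection onto $\cM_1$. Left multiplications by $E_S$ and $H$ on $\cM_1$ generate the left regular representation of $C*H$. Consider the algebra of operators
$$\mathcal R=\bigoplus_{\sigma,\tau\in W/W(Z)}\sigma\,(C*H)\,\varepsilon\,\tau^{-1}\cong\Mat_{|W/W(Z)|}(C*H).$$
By Proposition \ref{prop-local}(i), $B\varepsilon\subseteq\mathcal R$. Since $1=\sum_\tau\tau\varepsilon\tau^{-1}$, it follows that $B\subseteq\mathcal R$.

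Let $S_0$ be the set of polynomials that vanish identically on no component of $\cV(P)$. It is $W$-stable, and its elements are invertible in $C$, hence in $\mathcal R$. So $\mathcal R$ contains the Artinian ring $\bar\Lambda=(\Lambda/P\cap\Lambda)S_0^{-1}$, which is normalized by $W$. The local factors of $\bar\Lambda$ correspond to the components of $\cV(P)$, and $\varepsilon$ is the sum of the idempotents of the components parallel to $\fz$. Thus $s^{-1}\varepsilon\in\bar\Lambda$ for all $s\in S$. Each element of $C$ is the image of some $as^{-1}$ with $a\in F\cap E_S$ and $s\in S$. Therefore $\mathcal R=B\bar\Lambda=BS_0^{-1}$. So $\mathcal R$ is an Ore localization of $B$, and $\Frac B=\Frac\mathcal R$.

The skew field of $\C(\fz)*\Z^d$ is $\cD_d$, and $H$ acts on it by permuting the pairs of generators. So $\Frac(C*H)=\End\widetilde V\otimes(\cD_d*H)$. The algebra $\cD_d*H$ contains $\C(\fz)*H\cong\Mat_{|H|}(\C(\fz)^H)$, in which the averaging idempotent has rank one. Hence $\cD_d*H\cong\Mat_{|H|}(\cD_d^H)$. The noncommutative Noether problem has a positive solution for products of symmetric groups, that is, $\cD_d^H\cong\cD_d$ \cite{FMO}, \cite{FS}. Since $\dim\widetilde V=|W_Z|\dim V$, we get
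$$\Frac B\cong\Mat_{|W|\dim V}(\cD_d).$$
It remains to recall that $B\cong\Mat_{|W|}(A/P)$.
\end{proof}

\section{Proofs of main theorems}\label{sec-proofs}

\noindent{\bf Proof of Theorem A.}
(i) Let $(Z,V)$ be a cuspidal pair. By Theorem \ref{thm-modules}(i), $P(Z,V)$ is primitive, hence prime. Twisting $V$ does not change $\fm(V)$. Conjugating the pair by $\sigma\in W$ conjugates $P(Z,V)$ by the unit $\sigma$ of $F$. So $P(Z,V)$ depends only on the equivalence class of the pair.

Let $P$ be a prime ideal. The set $\cV(P)$ is nonempty. By Lemma \ref{lem-flat}, a component of maximal dimension is a translate of the Lie algebra of a subtorus $Z$. By Proposition \ref{prop-prime}, $F'/P_\dagger$ is a nonzero finite-dimensional algebra and $P=(P_\dagger)^\dagger$. Let $\widetilde V_1,\ldots,\widetilde V_k$ be the successive factors of a composition series of the left module $F'/P_\dagger$, starting from the bottom. Put $\fm_i=\fm(V_i)$. Since $P_\dagger$ is graded,
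$$\fm_1\cdots\fm_k\subseteq P_\dagger\subseteq\fm_i\quad\text{for all }i.$$
We have $(\fm_i^\dagger)_\dagger\subseteq\fm_i$. So Proposition \ref{prop-dagger}(i) gives
$$\fm_1^\dagger\cdots\fm_k^\dagger\subseteq P\subseteq\fm_i^\dagger\quad\text{for all }i.$$
As $P$ is prime, $P=P(Z,V_i)$ for some $i$. This proves surjectivity.

Suppose that $P(Z,V)=P(Z_1,V_1)$. By the first formula in \eqref{eq-PZV}, $Z$ and $Z_1$ are conjugate under $W$, so we may assume that they are equal. By the second formula, $V_1$ is then a twist of a $W(Z)$-conjugate of $V$. This proves injectivity.

By \eqref{eq-PZV} and Lemma \ref{lem-flat}, the space $\fz$ of a cuspidal pair is an intersection of kernels of weights of $N$. So only finitely many tori occur. For each of them, Lemma \ref{lem-finite}(ii) leaves finitely many $V$.

(ii) The module $M(x)$ is nonzero, so it has a simple subquotient. Now use (i) and Theorem \ref{thm-modules}(i).

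(iii) The closure of $\Supp M$ is given by \eqref{eq-closure} and \eqref{eq-PZV}. By Proposition \ref{prop-gk}, it remains to show that $\GK\widetilde M=d$, where $d=\dim Z$.

The support lies in one $\hW$-orbit and in finitely many affine subspaces of dimension $d$. So it has $O(k^d)$ points in a ball of radius $k$. The algebra $F$ is finitely generated and the multiplicities are bounded, by (C1) and Lemma \ref{lem-bound}. Hence $\GK\widetilde M\le d$.

On the other hand, $\Supp M$ is a finite union of chambers. Each chamber is a translate of the set of lattice points of a rational polyhedron. So it is a finite union of sets $x+\Z_{\ge0}\nu_1+\cdots+\Z_{\ge0}\nu_l$ with linearly independent $\nu_i\in X$. The closure of the support has dimension $d$, so $l=d$ for one of these sets. Take $0\ne v\in\widetilde M_x$. By \eqref{eq-p}, the vectors $r_{\nu_1}^{k_1}\cdots r_{\nu_d}^{k_d}v$ are nonzero, and they lie in distinct generalized eigenspaces. Hence $\GK\widetilde M\ge d$.\qed

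\bigskip
\noindent{\bf Proof of Theorem B.}
Let $(Z,V)$ be a cuspidal pair, and let $Y=y+\fz$ be a component of $\cV(P(Z,V))$. Choose $x\in Y$ at which all the coordinates that are nonconstant on $Y$ are outer. By Lemmas \ref{lem-flat} and \ref{lem-outer},
$$Y\subseteq x+\C^{O(x)}\subseteq\cV(P(Z,V)).$$
So $\fz=\C^{O(x)}$ is a coordinate subspace. The $W$-orbits of coordinate subspaces correspond to the vectors $0\le\bu\le\bv$. By \eqref{eq-quiver}, two pairs $(Z,V)$ and $(Z,V_1)$ are equivalent only if $V\cong V_1$. Thus (i) follows from Theorem A, with $P(\bu,V)=P(Z,V)$. Part (ii) is Theorem \ref{thm-modules}, and part (iii) is Proposition \ref{prop-frac}.\qed

\bigskip
\noindent{\bf Proof of Theorem C.}
By Theorem B, $\Ann M=P(\bu,V)$ for some pair $(\bu,V)$. The support of $M$ lies in one $\hW$-orbit, so the entries which are not outer take finitely many values. Hence there are finitely many distinct subspaces $x+\C^{O(x)}$ with $x\in\Supp M$. By Lemma \ref{lem-outer}, their union is $\overline{\Supp M}$. The subspaces of largest dimension are obtained from the minimal cores, by letting the deleted entries vary freely.

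By Theorem A(iii), the components of $\overline{\Supp M}$ are obtained in the same way from the tableaux in $\Supp V$. So the minimal cores have row lengths $\bu$ and form the set $\Supp V$. Part (ii) now follows from Theorems A(iii) and B(iii).

It remains to show that $V$ is determined by its support. We apply (C2) to $A=A(\bu,\bw)$. Choose $y\in\Supp V$ for which the real part of the sum of the entries is largest. Let $v\in V$ be an eigenvector of $\Gamma$ with character $y$. The generators of $A^+$ kill $v$. So $V$ is a quotient of the universal module generated by a vector with these two properties. Since $A=A^-\Gamma A^+$, that module is a Gelfand-Tsetlin module whose generalized eigenspace at $y$ is spanned by the generator. Therefore it has a unique simple quotient, and $V$ is determined by $y$.\qed

\begin{example}
Consider $\gl(3)$ with integral top row $c_1>c_2>c_3$. There are four primitive ideals, and the corresponding sets of minimal cores are as follows.
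\begin{itemize}
\item[(a)] The empty core. Here $\GK M=3$ and the Goldie rank is $1$.
\item[(b)] For $j=1$ or $j=2$, the cores consisting of one entry $x_{21}\in\frac12+\Z$ with $c_{j+1}<x_{21}<c_j$. Here $\GK M=2$ and the Goldie rank is $c_j-c_{j+1}$.
\item[(c)] The standard tableaux, up to permutations within rows. Here $M$ is finite-dimensional.
\end{itemize}
\end{example}

\end{document}
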